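# HYPERBOLICITY IS GENERIC FOR STOCHASTIC DIFFERENTIAL EQUATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Fix the noise vector fields of a stochastic differential equation (sde), however degenerate. We prove that for a residual and prevalent set of smooth drifts, every ergodic stationary measure not carried by the zeros of the noise has distinct, non-zero and algebraically independent Lyapunov exponents. This holds in every dimension, on $\mathbf R^d$ and on closed manifolds. It also holds among volume-preserving equations, where the only relation is that the exponents add up to zero. For noise without zeros on a closed manifold, hyperbolicity holds on a $C^\infty$ open and dense set of drifts. The proof identifies the high-frequency behavior of all derivatives of the exponents with elements of an enveloping algebra.

## 1. Introduction.

Let $M$ be $\mathbf R^d$ or a closed $d$-dimensional manifold, and let $\phi_t$ be the stochastic flow of the Stratonovich sde

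$$dX_t=b(X_t)\,dt+\sum_{j=1}^m\sigma_j(X_t)\circ dW^j_t. \tag{S}$$

An ergodic stationary probability measure of (S) has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. It is *hyperbolic* if none of them is zero.

Mohammed and Scheutzow ([M-S], cf. [C]) constructed transversal stable and unstable manifolds along hyperbolic stationary solutions. Hyperbolicity is an assumption in their theorem. For equilibria of ordinary differential equations, the corresponding assumption holds generically by the Kupka-Smale theorem. For general invariant measures of deterministic systems, the genericity of non-zero exponents is a well-known problem. In the smooth volume-preserving category it can fail robustly because of invariant tori ([P-C]).

We settle this problem for the stationary measures of sde's. The main result is Theorem 4.1. Fix $\sigma_1,\dots,\sigma_m$, and fix countably many smooth hypersurfaces in the space of possible spectra. *For a typical drift, no ergodic stationary measure that meets the noise has its spectrum on one of these hypersurfaces.* In particular, all such measures are hyperbolic and non-resonant. No non-degeneracy is assumed: the noise may be a single vector field supported in a small ball. We deduce that hyperbolicity holds on an open dense set of drifts when $M$ is closed and the noise has no zeros. On closed surfaces we also cover anticipating stationary solutions.

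Earlier general results for sde's concern the gaps between exponents, or the signs of their sum and of the extreme exponents. See [L], [Ba], [B-B-P] and [L-L-Z]. Bougerol ([Bo]) proved simplicity of the spectrum under a bracket condition on the frame bundle. Such a condition does not imply hyperbolicity. For example, suppose that $d$ is odd, $b=0$, the $\sigma_j$ are divergence-free, and volume is ergodic. Then time reversal forces the middle exponent to vanish, however rich the noise is (cf. [D-D-Z]). The ABC flows with additive noise also have a zero exponent ([L-L-Z]).

In deterministic dynamics, zero exponents have been removed by $C^1$-small perturbations ([B-B], [A-C-W]). They have also been removed by second-order expansions around algebraic models ([S-W], [R]), a method used for random isometries in [D-K]. We too use Taylor expansions, but we expand around an arbitrary equation, whose stationary measure is unknown.

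We therefore evaluate the $n$-th derivative of the spectrum on $n$ localized plane waves of high frequency. The leading term is obtained by applying an explicit element of the enveloping algebra of $\mathfrak{gl}_d$ to an unknown function and integrating against an unknown density. For shear waves, the span of these elements contains an ideal of finite codimension in the enveloping algebra of $\mathfrak{sl}_d$. It therefore contains many central elements. For these the unknown function drops out, and Harish-Chandra's theorem gives the answer.

Section 2 contains preliminaries, Section 3 the perturbation theorem, and Section 4 the genericity results. The algebraic step is proved in the Appendix.

## 2. Setting and preliminary results.

All vector fields are $C^\infty$. The $\sigma_j$ are fixed, and $M_0$ denotes their common zero set. The drift ranges over a translate $\mathcal D$ of a separable Fréchet space $\mathcal X$. We assume one of the following.

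**Hypothesis (Eu).** $M=\mathbf R^d$, $\mathcal X$ is the space of Schwartz vector fields, and $\mathcal D=b_0+\mathcal X$. The $\sigma_j$ and the Itô drift $b_0+\frac12\sum_j(D\sigma_j)\sigma_j$ have bounded derivatives of every order $\ge1$.

**Hypothesis (Cl).** $M$ is closed and connected, and $\mathcal D=\mathcal X$ consists of all vector fields.

**Hypothesis (Vol).** $M$ is closed and connected, $d\ge2$, and the $\sigma_j$ preserve a smooth volume. The space $\mathcal D=\mathcal X$ consists of all divergence-free vector fields.

In the first two cases put $\mathfrak g:=\mathfrak{gl}_d(\mathbf R)$ and $\mathfrak a:=\mathbf R^d$. Under (Vol), put $\mathfrak g:=\mathfrak{sl}_d(\mathbf R)$ and $\mathfrak a:=\{y:\sum y_i=0\}$, and use only charts in which the volume is Lebesgue measure.

In each case (S) generates a flow of diffeomorphisms, and the multiplicative ergodic theorem applies to every ergodic stationary probability measure $\mu$ ([Ku], [A]). We write $\lambda(b,\mu):=(\lambda_1,\dots,\lambda_d)\in\mathfrak a$.

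**Definition 2.1.**

Let $\mathcal N\subset\mathcal D$ belong to the $\sigma$-algebra generated by the analytic sets. Call $\mathcal N$ *thin* if there is a finite-dimensional subspace $\mathcal V\subset\mathcal X$ each of whose translates meets $\mathcal N$ in a relatively meagre, Lebesgue-null set. A property holds for *typical* drifts if it holds outside a countable union of thin sets.

Thin sets have the Baire property, so they are meagre by the Kuratowski-Ulam theorem ([Ke]). Thus a typical property holds on a residual set.

It is also prevalent in the sense of [H-S-Y]. Indeed, list bases of the countably many spaces $\mathcal V$ as $v_1,v_2,\dots$, scaled so that $\sum t_nv_n$ converges whenever all $|t_n|\le1$. Take the $t_n$ independent and uniform on $[-1,1]$. Thin sets are universally measurable. By Fubini's theorem, for every $b\in\mathcal D$ the drift $b+\sum t_nv_n$ has the property almost surely.

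Let $\mathcal I$ be the ideal generated by the $\sigma_j$ in the Lie algebra generated by $b,\sigma_1,\dots,\sigma_m$. We say that (H) holds at $x$ if, in a chart,

$$\{(Y(x),DY(x)):Y\in\mathcal I\}=\mathbf R^d\oplus\mathfrak g. \tag{H}$$

This condition is open in $(b,x)$. It is the parabolic Hörmander condition for the lift of (S) to the frame bundle, where under (Vol) we use frames of unit volume. Let $O$ be the open set of points where (H) holds.

The first proposition is a transversality argument of a familiar kind (cf. [Lo]).

**Proposition 2.1.**

(i) *For typical drifts, (H) holds at every point of $M\setminus M_0$.*

(ii) *Suppose $M_0$ lies in a countable union of smooth hypersurfaces. Then, for typical drifts, no stationary measure is carried by $M_0$.*

*Proof.*

Consider polynomial vector fields in a chart, divergence-free under (Vol). On a given closed ball they agree with elements of $\mathcal X$. To see this, cut off the field or, under (Vol), a primitive of the associated closed $(d-1)$-form. So we may take for $\mathcal V$ the space of such fields of a bounded degree.

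(i) Cover $M\setminus M_0$ by countably many closed balls, each in a chart where some $\sigma_j$ equals $\partial_1$. Under (Vol), the density in a flow box does not depend on $x_1$, and a change of $x_2$ makes it equal to $1$. Fix one ball. There $\partial_1^kb\in\mathcal I$ for all $k\ge1$.

Put $n:=2d+\dim\mathfrak g$, and let $\mathcal V$ consist of the fields of degree at most $2n+1$. We claim that

$$(x,v)\mapsto\big(\partial_1^{2k}(b+v)(x),\,D\partial_1^{2k}(b+v)(x)\big)_{k=1}^n\in(\mathbf R^d\oplus\mathfrak g)^n$$

is a submersion. Use coordinates $y$ centered at $x$. The $k$-th entry involves only the homogeneous parts of $v$ of degrees $2k$ and $2k+1$. So it suffices to show that every homogeneous field $w$ in our class equals $\partial_1u$ for another such field $u$. Take $u:=\int_0^{y_1}w\,dy_1$. Under (Vol), $\operatorname{div}u$ does not depend on $y_1$, and we subtract $(\int_0^{y_2}\operatorname{div}u\,dy_2)\,\partial_2$ from $u$. This proves the claim.

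The $n$-tuples that fail to span form finitely many submanifolds of codimension at least $d+1$. Their preimage therefore projects to a null subset of $\mathcal V$. The set of drifts for which (H) fails somewhere in the ball is closed, and hence it is thin.

(ii) A stationary solution lying in $M_0$ is an orbit of $b$. Cover $M_0$ by countably many compact pieces of hypersurfaces $\{\psi=0\}$, with $d\psi\ne0$, each in a coordinate ball. By Baire's theorem the orbit spends a time interval in one piece. At some point $x$ of that piece,

$$(b^k\psi)(x)=0,\qquad k=1,\dots,d, \tag{1}$$

where $b$ acts as a derivation. The drifts for which such a point exists form a closed set.

Let $\mathcal V$ consist of the fields of degree less than $d$. The condition $b(x)=0$ has codimension $d$ along $\mathcal V$. Suppose instead that (1) holds and $b(x)\neq0$. Choose $a,\eta$ with $d\psi(x)a\ne0$, $\eta\cdot a=0$ and $\eta\cdot b(x)\ne0$. The divergence-free variation $(\eta\cdot y)^{k-1}a$ changes the $k$-th expression in (1) at a non-zero rate and leaves the earlier ones unchanged. So the codimension is again $d$. Since $x$ varies in dimension $d-1$, the closed set above is thin. □

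Let $F$ be the bundle of complete flags $z=(x,V_1\subset\dots\subset V_d=T_xM)$, and let $F_S$ be its part over $S\subset M$. Functions on $M$ are also regarded as functions on $F$. A vector field $v$ lifts to a vector field $\hat v$ on $F$. The flow induces a diffusion $Z_t$ on $F$, with semigroup $P_t$ and generator

$$L:=\hat b+\tfrac12\sum_j\hat\sigma_j^2 .$$

Fix a Riemannian metric, the standard one under (Eu). Define $s_t(z)\in\mathbf R^d$ by requiring that the sum of its first $k$ coordinates be $\log|\det(D\phi_t(x)|_{V_k})|$. By Itô's formula,

$$s_t(Z_0)=\int_0^tq(Z_r)\,dr+\text{a martingale with quadratic variation }O(t), \tag{2}$$

where $q:F\to\mathbf R^d$ is smooth and bounded. Replacing $b$ by $b+v$ replaces $L$ by $L+\hat v$ and $q$ by $q+q_v$. Here $q_v$ is the derivative at $t=0$ of the quantity $s_t$ formed from the deterministic flow of $v$.

By Hörmander's theorem ([Ho]), the operators $L$, $L^*$, $\partial_t-L$ and $\partial_t-L^*$ are hypoelliptic over $O$, also after adding a smooth potential. The same holds on $M$ and on the frame bundle. The closed graph theorem gives the following fact.

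(R) *For solutions of a fixed homogeneous hypoelliptic equation, the topologies of $L^1_{loc}$ and $C^\infty$ coincide.*

A *lift* of $\mu$ is a stationary measure on $F$ that projects to $\mu$. Lifts exist because the fibres are compact. Part (i) of the next proposition is a local form of Bougerol's simplicity theorem.

**Proposition 2.2.**

*Let $\mu$ be ergodic and stationary, with $\mu(O)>0$.*

(i) *The exponents of $\mu$ are distinct.*

(ii) *For $\mu$-a.e. $x$ and Lebesgue-a.e. pair of flags at $x$, the distance between their images under $D\phi_n(x)$ tends to $0$ almost surely.*

(iii) *Every lift $\nu$ has a smooth density over $O$ and satisfies $\nu(q)=\lambda(b,\mu)$.*

*Proof.*

Let $x\in O$. The law of $(\phi_t(x),D\phi_t(x))$ on the frame bundle is smooth over $O$. Its singular part thus has mass at most $P(\phi_t(x)\notin O)$, which tends to $0$ with $t$. This mass cannot increase with $t$, since the flow acts by independent diffeomorphisms. So the law is absolutely continuous for all $t>0$.

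We use the following theorem of Ledrappier ([L]). Let $Y_{n+1}=f(Y_n,\omega_{n+1})$ be a stationary Markov chain driven by i.i.d. variables. Let $g(Y_n,\omega_{n+1})$ be invertible matrices with $\log\|g^{\pm1}\|$ integrable. If all exponents of their products coincide, then there is a measurable family $m_y$ of probability measures on projective space with $g(Y_0,\omega_1)_*m_{Y_0}=m_{Y_1}$ a.s.

Suppose an exponent $\alpha$ has multiplicity at least $2$. For the two-sided stationary solution, let $V\subset V'$ be the sums of the Oseledets spaces with exponents $>\alpha$ and $\ge\alpha$. They depend only on the past, so $(X_n,V_n,V_n')$ is a chain as above. Apply the theorem to the cocycle on $V'/V$. We find $y=(x,V,V')$ with $x\in O$ such that $(x',g):=(\phi_1(x),D\phi_1(x))$ almost surely satisfies

$$g_*m_y=m_{(x',gV,gV')}. \tag{3}$$

Let $\Pi$ be the stabilizer of $(V,V')$ in $GL(T_xM)$, or in $SL(T_xM)$ under (Vol). If $g$ and $gp$ both satisfy (3), with $p\in\Pi$, then $p$ fixes $m_y$. The identity component of $\Pi$ induces all of $SL(V'/V)$, which fixes no probability measure on projective space. So the stabilizer of $m_y$ is a null subgroup of $\Pi$. By Fubini's theorem, (3) defines a null subset of the frame bundle. This contradiction proves (i).

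Now each exterior power of $D\phi_n(x)$ has a simple top exponent. By Oseledets' theorem, any two flags transversal to the forward Oseledets flag approach each other, and each satisfies $s_n/n\to\lambda(b,\mu)$. Such flags have full Lebesgue measure, which proves (ii).

A lift $\nu$ solves $L^*\nu=0$, so it is smooth over $O$. Its absolutely continuous and singular parts are both stationary, because $P_t$ preserves absolute continuity. By ergodicity, the singular part projects to a multiple of $\mu$. It gives no mass to $F_O$, so it vanishes. Hence $s_n(Z_0)/n\to\lambda(b,\mu)$ a.s. when $Z_0$ has law $\nu$. Now (iii) follows from (2) and bounded convergence. □

## 3. The perturbation theorem.

Throughout this section, $b$ is fixed and $\mu$ is ergodic and stationary, with $\mu(O)>0$. Let $\nu$ be a lift of $\mu$, and let $U\subset O$ be the open set where the density of $\mu$ is positive. Let $B$ be a coordinate ball, a standard ball under (Eu), with

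$$\bar B\subset U\setminus M_0 .$$

The exponents do not depend on the metric, so we take it to be Euclidean near $\bar B$. Let $\mathcal X_B$ consist of the elements of $\mathcal X$ supported in $\bar B$.

Nothing is known about the diffusion outside $O$, and no rate of mixing is available. We therefore solve the Poisson equation by killing the process in $B$, as in Neveu's recurrent potential theory ([N]). Choose a smooth $\kappa:M\to[0,1]$ that is positive exactly on $B$, and set

$$Q_tf(z):=\mathbb E_z\big[e^{-\int_0^t\kappa(X_r)dr}f(Z_t)\big],\qquad Rf:=\int_0^\infty Q_tf\,dt .$$

For the two-sided stationary process, $\int_{-\infty}^0\kappa(X_r)\,dr=\infty$ a.s. A shift of time gives, for $f\ge0$,

$$\nu(\kappa Rf)=\mathbb E\Big[f(Z_0)\int_0^\infty\kappa(X_{-t})\,e^{-\int_{-t}^0\kappa(X_r)dr}\,dt\Big]=\nu(f). \tag{4}$$

By linearity, (4) also holds for bounded $f$.

**Lemma 3.1.**

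*For bounded continuous $f$, the function $Rf$ is finite and continuous on $F_U$, where it solves $(\kappa-L)Rf=f$ in the sense of distributions. The operator $Kg:=R(\kappa g)$ is compact on $C(F_{\bar B})$.*

*Proof.*

We first show that $R1$, a function on $M$, is locally integrable on $U$. Since $\kappa\le1$,

$$P_tR1\le e^tQ_tR1\le e^tR1 .$$

Let $M_\infty:=\{R1=\infty\}$. The last inequality shows that $R1_{M_\infty}=0$ off $M_\infty$. By (4) with $f=1$, the set $M_\infty$ is $\kappa\mu$-null. A second application of (4) gives $\mu(M_\infty)=0$.

Let $\mu_n$ be the restriction of $\mu$ to $\{R1\le n\}$. The measures $\mu_nP_t$ solve the forward equation and increase to $\mu$. By (R), their densities converge locally uniformly on $(0,\infty)\times O$. Given a compact $S\subset U$, we thus have $\mu_nP_1\ge\mu/2$ on $S$ for some $n$. Then

$$\int_SR1\,d\mu\le2\int P_1R1\,d\mu_n\le2en .$$

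For $f\in C_c^\infty(F)$, the function $Q_tf$ is a smooth solution of $(\partial_t-L+\kappa)u=0$ on $(0,\infty)\times F_U$. By (R) and the monotone class theorem, this remains true for bounded Borel $f$. We have $Q_tR|f|\le\|f\|_\infty R1$, so truncation and (R) show that it is also true of $Q_tRf$. Moreover, for each $\delta>0$, the derivatives of $Q_\delta Rf$ are bounded on compact subsets of $F_U$ by constants times $\|f\|_\infty$.

Since $|Rf-Q_\delta Rf|\le\delta\|f\|_\infty$, the function $Rf$ is continuous and $K$ is a norm limit of compact operators. To obtain the equation for $Rf$, integrate the equation for $Q_tf$ over $t$, noting that $Q_t1\to0$ wherever $R1<\infty$. □

On $F_U$ we thus have $R\kappa=1$ and, by Itô's formula,

$$R(\kappa-L)w=w,\qquad w\in C_c^\infty(F). \tag{5}$$

**Lemma 3.2.**

*There is a linear map $G$ from bounded smooth functions on $F$ to $C^\infty(F_U)$ such that, on $F_U$,*

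$$Gf=R\big(f-\nu(f)+\kappa Gf\big),\qquad -LGf=f-\nu(f). \tag{6}$$

*It has the following properties.*

(i) *On functions supported over $\bar B$, it is continuous for the $C^\infty$ topologies.*

(ii) *If $w\in C_c^\infty(F_B)$, then $G(-Lw)-w$ is constant.*

(iii) *If $f$ depends only on $x$, so does $Gf$.*

*Proof.*

We first show that $Kg=g$ forces $g$ to be constant. The function $u:=R(\kappa g)$ is bounded on all of $F$ and equals $g$ over $\bar B$. The bounded process

$$I_t:=\int_t^\infty e^{-\int_t^r\kappa(X_{r'})dr'}(\kappa g)(Z_r)\,dr$$

satisfies $I_t'=\kappa(X_t)I_t-(\kappa g)(Z_t)$. Its conditional expectation given the past up to time $t$ is $u(Z_t)$. Taking expectations, we get $P_tu=u$.

Take $x\in B$ and two flags at $x$ as in Proposition 2.2 (ii), and let $Z_n,Z_n'$ be their images. Then $u(Z_n)-u(Z_n')$ is a bounded martingale. For a.e. $x\in B$ there are a.s. infinitely many $n$ with $X_n\in B$. Along these times the martingale tends to $0$, by uniform continuity of $g$. So its initial value is $0$. By continuity, $g$ depends only on $x$, and hence so does $u$. Ergodicity of $\mu$ now shows that $g$ is constant.

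By the Fredholm alternative, $I-K$ has closed range of codimension one. By (4), this range is $\{g:\nu(\kappa g)=0\}$, and it contains $R(f-\nu(f))$. Let $g$ be the unique solution of

$$g-Kg=R(f-\nu(f)),\qquad\nu(\kappa g)=0,$$

and put $Gf:=R(f-\nu(f)+\kappa g)$. Then $Gf=g$ over $\bar B$. Lemma 3.1 gives (6), and hypoellipticity gives smoothness.

The map $G$ is continuous from the uniform norm to $C(F_U)$, so (i) follows from the closed graph theorem. For $f=-Lw$ we have $\nu(f)=0$, and (5) gives $w-Kw=Rf$. This proves (ii). For (iii), apply the Fredholm argument in the $K$-invariant subspace $C(\bar B)$. □

Over $\bar B$, represent a flag by a matrix $g\in GL_d(\mathbf R)$ whose first $k$ columns span $V_k$. Functions of the flag are then functions of $g$ invariant under right multiplication by upper triangular matrices $\tau$. For a matrix $E$, put

$$(\partial_Eu)(g):=\frac d{dt}\Big|_{t=0}u(e^{tE}g).$$

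Then $\hat v=v\cdot\nabla_x+\partial_{Dv(x)}$.

Define $s(g)\in\mathbf R^d$ by requiring that the sum of its first $k$ coordinates be $\log|ge_1\wedge\dots\wedge ge_k|$. We have

$$s(g\tau)=s(g)+(\log|\tau_{ii}|)_{i=1}^d. \tag{7}$$

Hence $\partial_Es$ is a function of the flag, and $q_v=\hat vs$. Set $h:=s+Gq$. For $v_1,\dots,v_n\in\mathcal X_B$, define

$$\Lambda_n(v_1,\dots,v_n):=\sum_{\pi}\nu\big(\hat v_{\pi(n)}G\,\hat v_{\pi(n-1)}G\cdots G\,\hat v_{\pi(1)}h\big)\in\mathbf R^d,$$

where $\pi$ runs over all permutations. This form is symmetric, multilinear and continuous. We extend it multilinearly to complex fields.

**Lemma 3.3.**

*Fix $v\in\mathcal X_B$ and $n\ge1$. As $\epsilon\to0$,*

$$\lambda(b+\epsilon v,\mu')=\lambda(b,\mu)+\sum_{k=1}^n\frac{\epsilon^k}{k!}\Lambda_k(v,\dots,v)+O(|\epsilon|^{n+1}), \tag{8}$$

*uniformly over the ergodic stationary measures $\mu'$ for the drift $b+\epsilon v$ that satisfy $\mu'(B)>0$.*

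*Proof.*

Let $\nu'$ be a lift of $\mu'$. We claim that, for bounded smooth $f$,

$$\nu'(f)=\nu(f)+\epsilon\,\nu'(\hat vGf). \tag{9}$$

Choose a ball $B'$ with $\bar B\subset B'\subset\bar B'\subset U$, and $\chi\in C_c^\infty(U)$ equal to $1$ near $\bar B'$. Put

$$\psi:=f-\nu(f)+L(\chi Gf).$$

Since $\nu'((L+\epsilon\hat v)(\chi Gf))=0$, the claim is equivalent to $\nu'(\psi)=0$.

By (5) and (6), $R\psi=(1-\chi)Gf$ on $F_U$. Thus $\psi$ and $R\psi$ both vanish over $\bar B'$. Let $T$ be the hitting time of $\bar B$. There is no killing before $T$, so $\mathbb E_zT\le R1(z)$. For $z$ over $\partial B'$, the strong Markov property gives

$$\mathbb E_z\int_0^T\psi(Z_t)\,dt=R\psi(z)-\mathbb E_zR\psi(Z_T)=0. \tag{10}$$

Let $R'$ be the operator $R$ for the perturbed process. Identity (4) holds for $\nu'$ and $R'$. In particular, $R'1(z)<\infty$ for $\kappa\nu'$-a.e. $z$. For such $z$, the integral defining $R'\psi(z)$ converges absolutely. It receives contributions only from the successive excursions that start over $\partial B'$ and end over $\bar B$. During each of them the killing factor is constant and the process is unperturbed. By (10), each contributes $0$. Hence $\nu'(\psi)=\nu'(\kappa R'\psi)=0$, which proves (9).

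For small $\epsilon$, the drift $b+\epsilon v$ satisfies (H) on $\bar B$. Proposition 2.2 (iii) and (9) give

$$\lambda(b+\epsilon v,\mu')=\nu'(q+\epsilon q_v)=\lambda(b,\mu)+\epsilon\,\nu'(\hat vh).$$

Apply (9) another $n$ times. The remainder is $\epsilon^{n+1}\nu'((\hat vG)^n\hat vh)$, and its integrand is a fixed bounded function. □

We next compute $\Lambda_n$ on rapidly oscillating fields.

**Definition 3.1.**

Let $A$ be a non-zero, non-negative quadratic form on $\mathbf R^d$. A *configuration* of length $n\ge2$ for $A$ is a list $(a_j,\xi_j)_{j=1}^n$ in $\mathbf R^d\times\mathbf R^d$ such that $\sum_j\xi_j=0$ and $A(\sum_{j\in I}\xi_j)>0$ for each non-empty proper subset $I$ of $\{1,\dots,n\}$. It is a *shear* configuration if $a_j\cdot\xi_j=0$ for all $j$. Its *symbol* is the operator

$$S:=\sum_\pi\frac{(\zeta_{n-1}\cdot a_{\pi(n)}+\partial_{E_{\pi(n)}})\cdots(\zeta_1\cdot a_{\pi(2)}+\partial_{E_{\pi(2)}})\,\partial_{E_{\pi(1)}}}{A(\zeta_1)\cdots A(\zeta_{n-1})}, \tag{11}$$

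where $E_j:=a_j\xi_j^{T}$ and $\zeta_k:=\xi_{\pi(1)}+\dots+\xi_{\pi(k)}$.

We use the forms $A_x(\xi):=\frac12\sum_j(\xi\cdot\sigma_j(x))^2$, which are non-zero for $x\in B$. Fix $x_0\in B$ and a configuration for $A_{x_0}$, required to be a shear configuration under (Vol). It is a configuration for $A_x$ for all $x$ in a neighborhood of $x_0$ in $B$. Write $S_x$ for the corresponding symbol.

Let $\chi$ be smooth, with compact support in that neighborhood, and put

$$v_j^N(x):=e^{iN\xi_j\cdot x}\big(\chi(x)a_j+N^{-1}w_j(x)\big).$$

Here $w_j:=0$ under (Eu) and (Cl). Under (Vol), choose $\eta_j$ with $\eta_j\cdot\xi_j=1$ and set

$$w_j:=-i\big((\eta_j\cdot\nabla\chi)\,a_j-(a_j\cdot\nabla\chi)\,\eta_j\big).$$

In that case $iNv_j^N=(\eta_j\cdot\nabla\psi)a_j-(a_j\cdot\nabla\psi)\eta_j$ with $\psi=\chi e^{iN\xi_j\cdot x}$, so $v_j^N$ is divergence-free.

**Lemma 3.4.**

*As $N\to\infty$,*

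$$N^{n-2}\Lambda_n(v_1^N,\dots,v_n^N)\to i^n\,\nu(\chi^nS_xh).$$

*For every non-empty proper subset $I$, the vector $\Lambda_{|I|}((v_j^N)_{j\in I})$ decays faster than any power of $N$.*

*Proof.*

Say that a family $f_N$ has *type* $(\zeta,k,u)$ if, for every $r$,

$$f_N=N^ke^{iN\zeta\cdot x}(u+N^{-1}u_{N,r})+O(N^{-r})\quad\text{in }C^r(F_{\bar B}).$$

Here $u$ and $u_{N,r}$ are smooth and supported over $\operatorname{supp}\chi$, and $u_{N,r}$ stays bounded in $C^\infty$ as $N\to\infty$. There are three rules.

(a) The family $\hat v_j^Nh$ has type $(\xi_j,1,i\chi\,\partial_{E_j}h)$.

(b) If $f_N$ has type $(\zeta,k,u)$, then $\hat v_j^Nf_N$ has type $(\zeta+\xi_j,\,k+1,\,i\chi(\zeta\cdot a_j+\partial_{E_j})u)$.

(c) Suppose $f_N$ has type $(\zeta,k,u)$ and is supported over $\operatorname{supp}\chi$, and that $A_x(\zeta)>0$ there. Then, up to an additive constant, $Gf_N$ has type $(\zeta,k-2,u/A_x(\zeta))$.

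Rules (a) and (b) follow by differentiation. For (c), write $A:=A_x(\zeta)$. Over a neighborhood of $\operatorname{supp}\chi$,

$$-L(e^{iN\zeta\cdot x}w)=N^2e^{iN\zeta\cdot x}A\,(1-N^{-1}L_N)w,$$

where $L_N$ is a second-order differential operator with coefficients bounded in $C^\infty$. Let $w_N$ be bounded in $C^\infty$ and supported over $\operatorname{supp}\chi$, and put

$$y_N:=N^{-2}e^{iN\zeta\cdot x}\sum_{l=0}^{p-1}(N^{-1}L_N)^l(w_N/A).$$

Then $-Ly_N-e^{iN\zeta\cdot x}w_N$ is supported over $\operatorname{supp}\chi$ and is $O(N^{r-p})$ in $C^r$. By Lemma 3.2 (ii), $G(-Ly_N)=y_N$ up to a constant. By Lemma 3.2 (i), each $C^r$ norm of $Gf$ over $\bar B$ is bounded by a constant times some $C^{r'}$ norm of $f$, for $f$ supported over $\bar B$. Taking $p$ and the order of approximation of $f_N$ large enough proves (c).

Apply these rules to each term of $\Lambda_{|I|}$. The constants in (c) are annihilated by the next $\hat v_j^N$. The integrand has frequency $\sum_{j\in I}\xi_j$ and order $2-|I|$, and it is integrated against the smooth density of $\nu$. If $I$ is proper, the frequency is non-zero, and integration by parts gives rapid decay. If $I=\{1,\dots,n\}$, the frequency is zero and the leading amplitudes add up to $i^n\chi^nS_xh$. □

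**Theorem 3.1.** *(Perturbation of the Lyapunov spectrum)*

*There is an integer $n_0$, depending only on $d$, with the following property. Let $b,\mu,B$ be as above, and put $\lambda:=\lambda(b,\mu)$. Let $\Phi$ be a smooth real function near $\lambda$ in $\mathbf R^d$ such that $D\Phi(\lambda)$ is not identically zero on $\mathfrak a$. Then, for each $v$ in an open dense subset of $\mathcal X_B$, there are $n\in\{1,\dots,n_0\}$ and $\alpha\ne0$ such that*

$$\Phi(\lambda(b+\epsilon v,\mu'))=\Phi(\lambda)+\alpha\epsilon^n+O(|\epsilon|^{n+1}),$$

*uniformly over the ergodic stationary measures $\mu'$ for $b+\epsilon v$ with $\mu'(B)>0$.*

*Proof.*

Take $n_0\ge2$ from Theorem 5.1 in the Appendix, or $n_0=2$ if $d=1$. Insert (8) into $\Phi$. By the chain rule, the coefficient of $\epsilon^n/n!$ is $\Psi_n(v,\dots,v)$, where

$$\Psi_n(v_1,\dots,v_n):=\sum_{\{I_1,\dots,I_r\}}D^r\Phi(\lambda)\big(\Lambda_{|I_1|}(v_{I_1}),\dots,\Lambda_{|I_r|}(v_{I_r})\big).$$

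The sum runs over the partitions of $\{1,\dots,n\}$, and $v_I:=(v_j)_{j\in I}$. The form $\Psi_n$ is continuous and symmetric. If it is not zero, then $\Psi_n(v,\dots,v)\ne0$ on an open dense set. So it suffices to derive a contradiction from the assumption that $\Psi_n=0$ for $2\le n\le n_0$.

Put $c:=\nabla\Phi(\lambda)$, and evaluate $\Psi_n$ on the fields $v_j^N$. By Lemma 3.4, all partitions with more than one block are negligible. Hence $\nu(\chi^nS_x(c\cdot h))=0$. Let $\chi\ge0$ concentrate at $x_0$, and let $\rho$ be the density of $\nu$. We obtain

$$\int_{F_{x_0}}S_{x_0}(c\cdot h)\,\rho=0 \tag{12}$$

for every permitted configuration of length at most $n_0$. Note that $\int_{F_{x_0}}\rho>0$, because $x_0\in U$.

On the fibre over $x_0$, the function $c\cdot h$ is $c\cdot s$ plus a smooth function of the flag. Put $\beta_i:=\frac{d+1}2-i$, and let $\bar c$ be the mean of the $c_i$. Theorem 5.1 and (12) give

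$$\sum_{i=1}^d\beta_i^{k-1}(c_i-\bar c)=0,\qquad k=2,\dots,d.$$

This identity is trivial for $k=1$. The $\beta_i$ are distinct, so Vandermonde's determinant shows that $c_i=\bar c$ for all $i$. Under (Vol), this contradicts the hypothesis on $\Phi$.

Under (Eu) or (Cl), we must have $\bar c\ne0$. Now $c\cdot q$ depends only on $x$. By Lemma 3.2 (iii), $c\cdot h$ is $\bar c\log|\det g|$ plus a function of $x$. Choose $\xi,a$ with $A_{x_0}(\xi)>0$ and $a\cdot\xi=1$, and put $E:=a\xi^T$. The configuration $(a,\xi),(a,-\xi)$ has symbol

$$S_{x_0}=-2A_{x_0}(\xi)^{-1}(\partial_E^2-\partial_E).$$

Since $\partial_E\log|\det g|=1$, we get $S_{x_0}(c\cdot h)=2\bar c/A_{x_0}(\xi)\neq0$. This contradicts (12). □

## 4. The generic hyperbolicity theorem.

We can now state the main result.

**Theorem 4.1.** *(Generic hyperbolicity)*

*Assume (Eu), (Cl) or (Vol). Let $\Sigma$ be a countable union of smooth hypersurfaces of $\mathfrak a$. For typical drifts $b$, every ergodic stationary measure $\mu$ with $\mu(M_0)<1$ has the following properties:*

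(a) $\lambda(b,\mu)\notin\Sigma$.

(b) *$\lambda_1>\dots>\lambda_d$, and no $\lambda_i$ is zero.*

(c) *$\lambda_1,\dots,\lambda_d$ are algebraically independent over $\mathbf Q$. Under (Vol), this assertion refers to $\lambda_1,\dots,\lambda_{d-1}$.*

*If $M_0$ lies in a countable union of smooth hypersurfaces, then for typical drifts these properties hold for every ergodic stationary measure.*

The last hypothesis holds whenever the $\sigma_j$ have no common zero of infinite order. Indeed, each point of $M_0$ is then a regular zero of some derivative of a component of some $\sigma_j$. Thus one non-zero real-analytic noise field is enough.

**Corollary 4.1.1.** *(Open and dense hyperbolicity)*

*Assume (Cl) or (Vol), and $M_0=\emptyset$. For an open dense set of drifts the following hold.*

(i) *There are finitely many ergodic stationary measures $\mu_1,\dots,\mu_k$. Each has a smooth density and a simple spectrum not containing $0$.*

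(ii) *For every $x\in M$, almost surely, the trajectory of $x$ equidistributes to some $\mu_i$ and $D\phi_t(x)$ has the exponents of $\mu_i$.*

*Under (Vol), $k=1$ and $\mu_1$ is the normalized volume.*

Let $(\Omega,P,\theta_t)$ be two-sided Wiener space with its shift. An *invariant measure of the flow* is a probability measure on $\Omega\times M$, with marginal $P$, that is invariant under $(\omega,x)\mapsto(\theta_t\omega,\phi_t(x,\omega))$. Ergodic stationary measures correspond to the ergodic invariant measures whose conditional measures on $M$ depend only on the past of $\omega$ ([A], Section 1.7). The correspondence preserves exponents. On $\Omega\times M$, the random variable $Y(\omega,x):=x$ is a stationary trajectory in the sense of [M-S].

**Corollary 4.1.2.** *(Stable and unstable manifolds)*

*Assume (Eu). For typical drifts, let $\mu$ be any ergodic stationary measure with $\mu(M_0)<1$ and $\int\log^+|x|\,d\mu<\infty$. Then the corresponding stationary trajectory $Y$ has transversal $C^\infty$ local stable and unstable manifolds of complementary dimensions, with all the properties in Theorem 3.1 of [M-S].*

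**Corollary 4.1.3.** *(Anticipating solutions on surfaces)*

*Assume (Cl) or (Vol), with $d\le2$ and $M_0$ contained in a countable union of smooth hypersurfaces. For typical drifts, every ergodic invariant measure of the flow is hyperbolic. In particular, every stationary trajectory $Y:\Omega\to M$, anticipating or not, is hyperbolic.*

**Remarks.**

(i) Each $\mu_i$ in Corollary 4.1.1 is of one of two kinds. If $\lambda_1<0$, its sample measures are finite sets of random sinks ([LJ]). If $\lambda_1>0$, they are SRB measures ([L-Y], cf. [L-Z]). The critical case $\lambda_1=0$ is confined to a nowhere dense set of drifts.

(ii) Stationary measures carried by $M_0$ are invariant measures of the ordinary differential equation $\dot x=b(x)$. We make no claim about their exponents. Nor do we make any claim about anticipating stationary trajectories when $d\ge3$.

*Proof of Theorem 4.1.*

Cover $\Sigma$ by countably many sets $\Sigma'=\mathfrak a\cap\{\Phi=0\}$, where $\Phi$ is smooth on an open subset of $\mathbf R^d$ and $D\Phi|_{\mathfrak a}\ne0$. Choose a countable base of $M\setminus M_0$ consisting of coordinate balls $B$ with $\bar B\cap M_0=\emptyset$. Fix one pair $(\Sigma',B)$.

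Let $\mathcal A$ be the set of drifts $b$ that satisfy (H) on $\bar B$ and have an ergodic stationary measure $\mu$ with

$$\lambda(b,\mu)\in\Sigma',\qquad \mu\ge\delta\cdot\text{Lebesgue measure on }B\ \text{ for some }\delta>0 .$$

We check that these are Borel conditions on $(b,\mu)$. Stationarity is a closed condition, and so is the lower bound for fixed $\delta$. Ergodicity means that $T^{-1}\int_0^TP_tf\,dt\to\mu(f)$ in $L^2(\mu)$ for all $f$ in a countable uniformly dense subset of $C_c(M)$. Finally,

$$\lambda_1+\dots+\lambda_k=\lim_{n\to\infty}\frac1n\int\mathbb E\log\|\wedge^kD\phi_n(x)\|\,d\mu(x),$$

and the integrand is continuous in $(b,x)$. So $\mathcal A$ is the projection of a Borel set, and hence analytic.

For $v$ in a countable dense subset of $\mathcal X_B\setminus\{0\}$ and $l\ge1$, put

$$\mathcal A_{v,l}:=\{b\in\mathcal A:\ b+\epsilon v\notin\mathcal A\text{ whenever }0<|\epsilon|<1/l\}.$$

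By Theorem 3.1, these sets cover $\mathcal A$. Each is a difference of two analytic sets and meets every line parallel to $v$ in a countable set. So each is thin.

Now let $b$ satisfy (H) on $M\setminus M_0$ and lie in none of the sets $\mathcal A$. Such drifts are typical by Proposition 2.1 (i). If $\mu$ is ergodic and $\mu(M_0)<1$, then its density on $M\setminus M_0$ is smooth and has a positive lower bound on one of the balls $B$. Hence $\lambda(b,\mu)\notin\Sigma$. This proves (a).

For (b), use Proposition 2.2 (i), and apply (a) to the hyperplanes $\{y_i=0\}$.

For (c), apply (a) to all sets $\{p=0,\ \nabla p\ne0\}$, where $p$ is a rational polynomial on $\mathfrak a$. If a non-zero rational polynomial vanishes at a point, then one of least degree has non-zero gradient there.

The last assertion follows from Proposition 2.1 (ii). □

*Proof of Corollary 4.1.1.*

The set $\mathcal H$ of drifts satisfying (H) on all of $M$ is open and dense. Put

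$$C(b):=\sup\{\operatorname{Lip}(P_1f):f\in C(M),\ |f|\le1\}.$$

This function is lower semicontinuous, and it is finite on $\mathcal H$ by (R). By Baire's theorem it is locally bounded on an open dense set $\mathcal H_1\subset\mathcal H$. The Lipschitz bound extends to Borel functions $f$ with $|f|\le1$.

Two distinct ergodic measures are separated by a Borel set $S$. Then $P_11_S$ equals $1$ on the support of one and $0$ on the support of the other. Their supports are therefore at distance at least $1/C(b)$. So the number $k(b)$ of ergodic measures is locally bounded on $\mathcal H_1$.

Let $b_n\to b\in\mathcal H_1$. Along a subsequence, $k(b_n)$ is constant and the ergodic measures of $b_n$ converge to stationary measures of $b$ with disjoint supports. Hence $k$ is upper semicontinuous. Being a positive integer, it is locally constant on an open dense set $\mathcal H_2\subset\mathcal H_1$.

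If $b\in\mathcal H_2$, the limits just obtained are $k(b)$ in number, so they are exactly the ergodic measures of $b$. Along a further subsequence, lifts converge to lifts. By Proposition 2.2 (iii), the exponents converge. Thus the drifts all of whose ergodic measures are hyperbolic form an open subset of $\mathcal H_2$. This subset is dense by Theorem 4.1, which proves (i).

Let $u(x)$ be the probability of the event in (ii). Then $P_tu=u$, so $u$ is continuous, and $u=1$ on the support of each $\mu_i$. The set where $u$ is minimal is compact, and the diffusion cannot leave it. So it carries some $\mu_i$, and $u\equiv1$.

Under (Vol), volume is stationary, so the disjoint closed supports cover $M$. Since $M$ is connected, $k=1$. □

*Proof of Corollaries 4.1.2 and 4.1.3.*

For the first corollary, apply Theorem 3.1 of [M-S] to the Itô form of (S) over the ergodic system $\Omega\times M$. Its regularity hypotheses follow from (Eu), and $Y$ is hyperbolic by Theorem 4.1.

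For the second, we use Crauel's invariance principle ([Cr], cf. [A-V]). If an ergodic invariant measure of the flow has no positive exponent, then its conditional measures depend only on the past. If it has no negative exponent, they depend only on the future.

When $d\le2$, a non-hyperbolic ergodic invariant measure satisfies one of these two conditions. It therefore corresponds to a non-hyperbolic ergodic stationary measure of (S) or of the time-reversed equation. The latter has the same noise fields and drift $-b$. For typical $b$, Theorem 4.1 excludes both possibilities. □

## 5. Appendix. The algebra of shear symbols.

This appendix uses only Definition 3.1, the operators $\partial_E$ and the function $s$. Let $d\ge2$, and fix a non-zero, non-negative quadratic form $A$. Recall that $\beta_i=\frac{d+1}2-i$ and that $\bar c$ is the mean of the coordinates of $c$.

**Theorem 5.1.**

*There is an integer $n_0$, depending only on $d$, with the following property. For each $k=2,\dots,d$, some linear combination $T_k$ of symbols of shear configurations of length at most $n_0$ satisfies*

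$$T_k(c\cdot s+u)=k\sum_{i=1}^d\beta_i^{k-1}(c_i-\bar c)$$

*for all $c\in\mathbf R^d$ and all smooth functions $u$ of the flag.*

The left side is a function of the flag, so we may work on $SL_d(\mathbf R)$. Let $\mathcal U$ be the algebra of right-invariant differential operators on this group. It is generated by the $\partial_E$ with $E\in\mathfrak{sl}_d$, and $E\mapsto-\partial_E$ identifies it with the enveloping algebra. Let $\mathcal S_n\subset\mathcal U$ be the span of the shear symbols of length $n$. This space is finite-dimensional, so it is closed under limits of operators of order at most $n$.

Call a matrix $a\xi^T$ with $a\cdot\xi=0$ a *shear*. The shears $e_ie_j^T$ with $i\ne j$, together with the shears $(e_i+e_{i+1})(e_i-e_{i+1})^T$, form a basis of $\mathfrak{sl}_d$. The shears with $A(\xi)>0$ are dense among all shears.

**Lemma 5.1.**

(i) *$\partial_E^2\in\mathcal S_2$ for every shear $E$.*

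(ii) *If $S\in\mathcal S_n$ and $E\in\mathfrak{sl}_d$, then $\partial_ES+S\partial_E\in\mathcal S_{n+1}$.*

*Proof.*

By density, and by linearity in (ii), we may assume that $E=a\xi^T$ is a shear with $A(\xi)>0$.

The configuration $(a,\xi),(a,-\xi)$ has symbol $-2A(\xi)^{-1}\partial_E^2$. This proves (i).

For (ii), let $S$ be the symbol of the shear configuration $(a_j,\xi_j)_{j=1}^n$. For small $\delta>0$, adjoin the pair $(a_0,\xi_0):=(a,\delta\xi)$. Replace $\xi_1$ by $\xi_1-\delta\xi$, and replace $a_1$ by its orthogonal projection onto $(\xi_1-\delta\xi)^\perp$. This projection tends to $a_1$ as $\delta\to0$.

The frequency sums over $\{0\}$ and over $\{1,\dots,n\}$ are $\delta\xi$ and $-\delta\xi$. The sum over any other non-empty proper subset tends to a vector on which $A$ is positive. So we have a shear configuration of length $n+1$. Let $S(\delta)$ be its symbol.

In (11), the orderings in which the index $0$ comes first contribute

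$$\frac1{\delta^2A(\xi)}\,(S+o(1))\,\delta\partial_E .$$

Those in which it comes last contribute

$$\frac1{\delta^2A(\xi)}\,(-\delta\,\xi\cdot a+\delta\partial_E)\,(S+o(1)),$$

where $\xi\cdot a=0$. All other orderings contribute $O(1)$. Hence

$$\delta A(\xi)S(\delta)\to S\partial_E+\partial_ES\qquad\text{as }\delta\to0 .$$

This proves (ii). □

The ideal constructed below annihilates the exterior powers of $\mathbf R^d$. These representations are also known to be the exceptional ones in the theory of tensor modules over Lie algebras of vector fields (see [B-F]). The theorems of Poincaré-Birkhoff-Witt, Weyl and Harish-Chandra that we use can be found in [Hu].

*Proof of Theorem 5.1.*

Let $J_2$ be the span of the operators $\partial_E^2$ with $E$ a shear. Let $J_{n+1}$ be the span of the operators $\partial_ES+S\partial_E$ with $S\in J_n$ and $E\in\mathfrak{sl}_d$. These spaces do not depend on $A$, and $J_n\subset\mathcal S_n$ by Lemma 5.1.

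Each $J_n$ is finite-dimensional and invariant under the adjoint action of $SL_d(\mathbf R)$. It is therefore invariant under commutators with every $\partial_E$. So $J:=\sum_nJ_n$ is closed under both commutators and anticommutators with the generators. Hence $J$ is a two-sided ideal. It contains the squares of the elements of a basis of $\mathfrak{sl}_d$. By the Poincaré-Birkhoff-Witt theorem, $\mathcal U/J$ is finite-dimensional.

By Weyl's theorem, the left module $\mathcal U/J$ is a direct sum of irreducible representations. The Casimir element $\Delta$, taken without constant term, acts on each non-trivial summand by a non-zero real scalar. Choose a real polynomial $p$ that vanishes at these scalars and satisfies $p(0)=1$.

If $z\in\mathcal U$ has no constant term, then it annihilates the trivial summands. So $p(\Delta)z$ annihilates all of $\mathcal U/J$. Applying it to the class of $1$, we obtain

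$$p(\Delta)z\in J. \tag{13}$$

Now let $z$ be central in $\mathcal U$. Then $z$ is also left-invariant, and it is central among the left-invariant operators. Let $y\in\mathbf R^d$, and let $u\neq0$ be a smooth function of the flag. By (7), the function $e^{y\cdot s}u$ is a highest weight vector of weight $y$ for the right regular representation. Harish-Chandra's theorem gives

$$z(e^{y\cdot s}u)=\gamma_z(y+\beta)\,e^{y\cdot s}u, \tag{14}$$

where $z\mapsto\gamma_z$ is an isomorphism from the center onto the symmetric polynomials on $\mathbf R^d/\mathbf R(1,\dots,1)$.

For $k=2,\dots,d$, let $z_k$ be the central element with

$$\gamma_{z_k}(y)=\sum_i(y_i-\bar y)^k-\sum_i\beta_i^k .$$

Taking $y=0$ in (14) shows that $z_k$ annihilates every function of the flag. In particular, it has no constant term. Next take $u=1$ and $y=tc$ in (14), and differentiate at $t=0$. This gives

$$z_k(c\cdot s)=k\sum_i\beta_i^{k-1}(c_i-\bar c).$$

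Put $T_k:=p(\Delta)z_k$. Since $p(\Delta)$ fixes constants, $T_k$ satisfies the required identity. By (13), the finitely many operators $T_k$ lie in $J_2+\dots+J_{n_0}$ for some $n_0$ depending only on $d$. This space is contained in $\mathcal S_2+\dots+\mathcal S_{n_0}$. □

## References

[A] Arnold, L., *Random Dynamical Systems*, Springer (1998).

[A-C-W] Avila, A., Crovisier, S., and Wilkinson, A., Diffeomorphisms with positive metric entropy, *Publ. Math. IHÉS* 124 (2016), 319-347.

[A-V] Avila, A., and Viana, M., Extremal Lyapunov exponents: an invariance principle and applications, *Invent. Math.* 181 (2010), 115-178.

[B-B] Baraviera, A., and Bonatti, C., Removing zero Lyapunov exponents, *Ergodic Theory Dynam. Systems* 23 (2003), 1655-1670.

[Ba] Baxendale, P. H., Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms, *Probab. Th. Rel. Fields* 81 (1989), 521-554.

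[B-B-P] Bedrossian, J., Blumenthal, A., and Punshon-Smith, S., A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, *Invent. Math.* 227 (2022), 429-516.

[B-F] Billig, Y., and Futorny, V., Representations of Lie algebra of vector fields on a torus and chiral de Rham complex, arXiv:1108.6092.

[Bo] Bougerol, P., Comparaison des exposants de Lyapounov des processus markoviens multiplicatifs, *Ann. Inst. H. Poincaré Probab. Statist.* 24 (1988), 439-489.

[C] Carverhill, A., Flows of stochastic dynamical systems: ergodic theory, *Stochastics* 14 (1985), 273-317.

[Cr] Crauel, H., Non-Markovian invariant measures are hyperbolic, *Stoch. Proc. Appl.* 45 (1993), 13-28.

[D-D-Z] DeWitt, J., Dolgopyat, D., and Zhang, Z., Ergodicity of (co)expanding on average random dynamical systems, arXiv:2605.21199.

[D-K] Dolgopyat, D., and Krikorian, R., On simultaneous linearization of diffeomorphisms of the sphere, *Duke Math. J.* 136 (2007), 475-505.

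[Ho] Hörmander, L., Hypoelliptic second order differential equations, *Acta Math.* 119 (1967), 147-171.

[Hu] Humphreys, J. E., *Introduction to Lie Algebras and Representation Theory*, Springer (1972).

[H-S-Y] Hunt, B. R., Sauer, T., and Yorke, J. A., Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992), 217-238.

[Ke] Kechris, A. S., *Classical Descriptive Set Theory*, Springer (1995).

[Ku] Kunita, H., *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press (1990).

[L] Ledrappier, F., Positivity of the exponent for stationary sequences of matrices, in *Lyapunov Exponents*, Lecture Notes in Math. 1186, Springer (1986), 56-73.

[L-Y] Ledrappier, F., and Young, L.-S., Entropy formula for random transformations, *Probab. Th. Rel. Fields* 80 (1988), 217-240.

[LJ] Le Jan, Y., Équilibre statistique pour les produits de difféomorphismes aléatoires indépendants, *Ann. Inst. H. Poincaré Probab. Statist.* 23 (1987), 111-120.

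[L-Z] Lian, Z., and Zhang, J., Uniqueness of SRB measures for stochastic differential equations, arXiv:2611.01725.

[L-L-Z] Liu, Z., Liu, Z., and Zhang, L., Lyapunov exponents of volume-preserving stochastic flows: quantitative lower bounds and positivity criteria, arXiv:2612.31843.

[Lo] Lobry, C., Une propriété générique des couples de champs de vecteurs, *Czechoslovak Math. J.* 22 (1972), 230-237.

[M-S] Mohammed, S.-E. A., and Scheutzow, M. K. R., The stable manifold theorem for stochastic differential equations, *Ann. Probab.* 27 (1999), 615-652.

[N] Neveu, J., Potentiel markovien récurrent des chaînes de Harris, *Ann. Inst. Fourier* 22 (1972), 85-130.

[P-C] Pesin, Ya., and Climenhaga, V., Open problems in the theory of non-uniform hyperbolicity, *Discrete Contin. Dyn. Syst.* 27 (2010), 589-607.

[R] Ruelle, D., Perturbation theory for Lyapunov exponents of a toral map: extension of a result of Shub and Wilkinson, *Israel J. Math.* 134 (2003), 345-361.

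[S-W] Shub, M., and Wilkinson, A., Pathological foliations and removable zero exponents, *Invent. Math.* 139 (2000), 495-508.
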